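\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\M}{\mathbb{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\MR}{MR}
\DeclareMathOperator{\Tr}{Tr}

\title{A proof of Kueker's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kueker's conjecture: a countable complete theory whose uncountable models are all $\aleph_0$-saturated is either $\aleph_0$-categorical or $\aleph_1$-categorical. This was known for stable theories, but was open even for simple and NSOP$_1$ theories. We show that, in a theory which satisfies the hypothesis and is not $\aleph_0$-categorical, all types over finite sets have finite multiplicity, there is a strongly minimal set, and prime models over finite sets contain no infinite ladder. From this we deduce $\omega$-stability.
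\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Morley's theorem may be read as a statement about saturation: a countable theory is categorical in an uncountable cardinal exactly when all of its uncountable models are saturated. Kueker conjectured that categoricity in some infinite cardinal already follows if the uncountable models are saturated over \emph{finite} sets. Buechler \cite{Bue} proved this for superstable theories. Hrushovski \cite{Hru} proved it for stable theories, and also for theories that interpret an infinite linear order or have Skolem functions.

What remains is a problem about unstable theories, and it is a natural test for the program of extending stability theory by means of independence relations. That program has equipped simple theories with non-forking independence and NSOP$_1$ theories with Kim-independence, which Kaplan and Ramsey showed to satisfy symmetry, the independence theorem, and transitivity over models \cite{KR20, KR21}. Nevertheless, to our knowledge, the conjecture has remained open even for simple theories. There, Shami \cite{Sha} showed that a counterexample would eliminate $\exists^{\infty}$ and interpret weakly minimal formulas. In another direction, Tanovi\'c \cite{Tan} showed that a counterexample with infinite $\dcl(\emptyset)$ cannot have the strict order property, which settles the case of NIP theories with infinite $\dcl(\emptyset)$.

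The difficulty is that the hypothesis concerns only types over finite sets, and two kinds of complexity can escape it. First, a type over a finite set might split into continuum many strong types. In that case naming the algebraic closure destroys the hypothesis, and one cannot reduce to Tanovi\'c's setting. Secondly, even in the presence of a strongly minimal set, a definable family might have tame members over the prime model and an unstable generic member. The same might happen inside that member, and so on, with the instability pushed to an infinite set of parameters. We rule out both possibilities, with no classification-theoretic assumption on the theory. This gives our main theorem:

\begin{thm*}
Suppose $T$ is a countable complete theory with infinite models. The following are equivalent:
\begin{enumerate}
\item Every uncountable model of $T$ is $\aleph_0$-saturated.
\item Every model of $T$ of cardinality $\aleph_1$ is $\aleph_0$-saturated.
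\item $T$ is $\aleph_0$-categorical or $\aleph_1$-categorical.
\end{enumerate}
\end{thm*}

The equivalence of (1) and (2) follows from the L\"owenheim--Skolem theorem, and (3)$\implies$(1) follows from the theorems of Ryll-Nardzewski and Morley. The direction (1)$\implies$(3) is Kueker's conjecture, and we prove it in Theorem \ref{main}.

Multiplicities are treated in Sections \ref{isolated section} and \ref{multiplicity section}. We first show that isolated types have finite multiplicity, using only smallness and the minimality of prime models, and then extend this to all types over finite sets. At that point Tanovi\'c's theorem applies, and in Section \ref{sm section} we obtain a strongly minimal set $D$. In Section \ref{ladder section} we filter the definable sets of a prime model by iterated families indexed by $D$. The main point is that passing from a set to a definable family of its subsets does not raise the level in this filtration, and it follows that prime models contain no ladders. In Section \ref{stable section} we use this to show that the theory is $\omega$-stable. Although the theorem covers simple and NSOP$_1$ theories, Kim-independence is not used in the proof.

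\section{Preliminaries}

Throughout, $T$ is a complete theory in a countable language with infinite models, and $\M$ is a monster model of $T^{\mathrm{eq}}$. Models, $\acl$, and $\dcl$ are taken in $T^{\mathrm{eq}}$, and finite tuples are treated as elements. The letters $B$ and $F$, possibly decorated, denote \emph{finite} sets. We identify a formula with the set it defines, write $X(M)$ for $X \cap M$, and write $p(\M)$ for the set of realizations of a type $p$.

\subsection{Kueker theories}

\begin{defn}
$T$ is a \emph{Kueker theory} if it is not $\aleph_0$-categorical and all of its uncountable models are $\aleph_0$-saturated.
\end{defn}

We will use the following two theorems.

\begin{fact}\label{known}
\text{ }
\begin{enumerate}
\item \cite{Hru} A stable Kueker theory is $\aleph_1$-categorical.
\item \cite{Tan} A one-sorted Kueker theory in which infinitely many elements of the home sort are definable over $\emptyset$ does not have the strict order property.
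\end{enumerate}
\end{fact}

\emph{From now until Theorem \ref{main}, we assume that $T$ is a Kueker theory.} This is preserved by naming finitely many constants, which we do freely. The lemmas of this subsection are essentially known. They go back to \cite{Hru}, except that Lemma \ref{deissler} is a form of Deissler's analysis of minimal models \cite{Dei}. We include proofs.

\begin{lem}\label{small}
For every $B$, there are only countably many types over $B$, so there is a countable atomic model $M_B$ over $B$. No countable model atomic over $B$ is a proper elementary submodel of another.
\end{lem}

\begin{proof}
An Ehrenfeucht--Mostowski model generated by a sequence of length $\omega_1$ realizes only countably many types over $\emptyset$, and it is $\aleph_0$-saturated. This gives the first statement. If the second failed then, by uniqueness of countable atomic models, we could build a strictly increasing continuous $\omega_1$-chain of them. The union would be uncountable and would omit every non-isolated type over $B$. Such a type exists since $T$ is not $\aleph_0$-categorical.
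\end{proof}

If $B \subseteq B' \subseteq M_B$, then $M_B$ is also atomic over $B'$, and elements of $M_B$ with the same type over $B'$ are conjugate under $\Aut(M_B/B')$.

\begin{lem}\label{good}
Suppose $\G$ is a non-empty class of finite sets, closed under subsets, such that $Fa \in \G$ whenever $F \in \G$ and $\tp(a/BF)$ is isolated. Call a set \emph{good} if all of its finite subsets are in $\G$.
\begin{enumerate}
\item Every countable good set is contained in a countable good model containing $B$.
\item If, for every countable good model $N \supseteq B$, there is $z \notin N$ with $Nz$ good, then every type over $B$ is realized by a member of $\G$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be countable and good, and let $\varphi(x)$ be a consistent formula over $BE$. Write $E$ as an increasing union of finite sets $F_n$, with $\varphi$ over $BF_0$. Choose formulas $\varphi_n$ isolating complete types over $BF_n$, with $\varphi_0 \vdash \varphi$ and $\varphi_{n+1} \vdash \varphi_n$. If $a$ satisfies every $\varphi_n$, then $Ea$ is good. Iterating gives (1). Under the hypothesis of (2), we obtain a strictly increasing $\omega_1$-chain of countable good models. Its union is good and $\aleph_0$-saturated.
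\end{proof}

\begin{lem}\label{deissler}
Let $M = M_B$. Suppose $Q(a,F)$ is a property of $a \in M$ and $B \subseteq F \subseteq M$ which is invariant under $\Aut(M/B)$, is preserved by enlarging $F$, and holds when $a \in F$. If $Q(a,B)$ fails, then there are $B \subseteq B' \subseteq M$ and $b \in M$ such that $Q(a,B')$ fails, but $Q(a',B'b)$ holds for every $a' \in M$ with $a' \equiv_{B'} a$.
\end{lem}

\begin{proof}
Suppose that, whenever $Q(a,B')$ fails, every consistent formula over $B'$ has a solution $b \in M$ for which $Q(a,B'b)$ fails. By the Tarski--Vaught test, we can then build $N \prec M$ containing $B$ such that $Q(a,F)$ fails for all $B \subseteq F \subseteq N$. Then $a \notin N$, contradicting Lemma \ref{small}.

So there are $B'$ and a consistent $\psi$ over $B'$ such that $Q(a,B')$ fails and $Q(a,B'b)$ holds for all $b \in \psi(M)$. Fix one such $b$. Given $a'$, take $\tau \in \Aut(M/B')$ with $\tau(a') = a$. Then $Q(a,B'\tau(b))$ holds, hence so does $Q(a',B'b)$.
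\end{proof}

\begin{defn}
A $B$-definable set $\theta$ is \emph{almost minimal over} $B$ if $\theta(M_B) \subseteq \acl(B)$ and exactly one non-algebraic type over $B$ contains $\theta$.
\end{defn}

In this case $\theta \cap \acl(B)$ is infinite, so some non-realized global type is finitely satisfiable in it.

\begin{lem}\label{almost minimal}
If $X$ is an infinite $B$-definable set and $N \supseteq B$ is a model, then there are $B \subseteq B' \subseteq N$ and $\theta \subseteq X$ such that $\theta$ is almost minimal over $B'$.
\end{lem}

\begin{proof}
We may assume $N = M_B$. If some $a \in X(N)$ is not algebraic over $B$, apply Lemma \ref{deissler} to the property $a \in \acl(F)$. Replacing $X$ by the set isolating $\tp(a/B')$ and $B$ by $B'b$, we may therefore assume $X(N) \subseteq \acl(B)$. The non-algebraic types over $B$ in $X$ form a non-empty countable compact space. Let $\theta \subseteq X$ isolate a point of this space.
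\end{proof}

\subsection{Ladders and strongly minimal sets}

A \emph{ladder} for $\varphi(x,y)$ is a pair of sequences $(a_i)_{i<\omega}$, $(b_i)_{i<\omega}$ such that $\varphi(a_i,b_j)$ holds for $i<j$ and fails for $i>j$. Interchanging the sequences gives a ladder for the negation of the transposed formula. A model $M$ \emph{contains no ladder} if no formula over $M$ has a ladder consisting of elements of $M$. The next two lemmas are standard; see \cite{Pil, BY}.

\begin{lem}\label{onesided}
Suppose $N \subseteq E$, where $N$ is a model, and $p(x) \in S(E)$ is finitely satisfiable in $N$ and contains the $N$-definable set $X$. Suppose the formula $\varphi(x,y)$ over $N$ has no ladder with all $a_i \in X(N)$ and $b_i \in E$. Then there are $c_1,\ldots,c_k \in X(N)$ such that, for every $b \in E$, if $\models \bigwedge_i \varphi(c_i,b)$ then $\varphi(x,b) \in p$.
\end{lem}

\begin{proof}
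Otherwise, alternately choose $b_j \in E$ with $\neg\varphi(x,b_j) \in p$ and $\varphi(a_i,b_j)$ for all $i<j$, and $a_j \in X(N)$ with $\neg\varphi(a_j,b_i)$ for all $i \leq j$. This is a ladder.
\end{proof}

\begin{lem}\label{stable model}
Suppose $M$ contains no ladder, $p(x)$ and $q(y)$ are types over $M$, and $\varphi(x,y)$ is over $M$.
\begin{enumerate}
\item The set $\{b \in M : \varphi(x,b) \in p\}$ is defined by a formula $d_p\varphi(y)$ over $M$. Likewise, there is a formula $d_q\varphi(x)$.
\item $d_q\varphi(x) \in p$ if and only if $d_p\varphi(y) \in q$.
\end{enumerate}
\end{lem}

\begin{proof}
If (1) fails, the set in question is not a Boolean combination of sets $\varphi(a,M)$ with $a \in M$. So we may choose $b_j,b'_j \in M$ with $\varphi(x,b_j) \wedge \neg\varphi(x,b'_j) \in p$ and $\varphi(a_i,b_j) \leftrightarrow \varphi(a_i,b'_j)$ for $i<j$, and then $a_j \in M$ satisfying $\varphi(x,b_i) \wedge \neg\varphi(x,b'_i)$ for $i \leq j$. This is a ladder for $\varphi(x,y) \leftrightarrow \varphi(x,y')$.

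For (2), suppose $d_q\varphi \in p$ and $\neg d_p\varphi \in q$. Alternately choose $a_j \in M$ with $d_q\varphi(a_j)$ and $\neg\varphi(a_j,b_i)$ for $i<j$, and $b_j \in M$ with $\neg d_p\varphi(b_j)$ and $\varphi(a_i,b_j)$ for $i \leq j$. This is again a ladder. For the converse, replace $\varphi$ by $\neg\varphi$.
\end{proof}

The following holds in any theory. Parts (1) and (2) are standard. Part (3) is the existence of strong germs, proved for stably dominated types in \cite{HHM} and for generically stable types in \cite{ACP}.

\begin{fact}\label{sm facts}
Suppose $D$ is a $\emptyset$-definable strongly minimal set.
\begin{enumerate}
\item No formula has a ladder with all $a_i \in D^n$. Every definable subset of $D^n$ is definable over a finite tuple from $D$.
\item Every global type in $D^n$ is definable over a finite tuple from $D$, and is finitely satisfiable in any model over which it is definable. Every type in $D^n$ over a model $M$ has a global extension definable over $M$.
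\item Suppose $q$ is a global type in $D^n$ definable over $E$, and $(f_y)$ is an $E$-definable family of functions on $D^n$. Let $e$ be the \emph{germ} of $f_b$ at $q$, that is, the class of $b$ under the $E$-definable equivalence relation ``$f_y(x) = f_{y'}(x)$ is in $q$''. Then $f_b(d) \in \dcl(Eed)$ whenever $d \models q|_{Eb}$.
\end{enumerate}
\end{fact}

We call a definable set \emph{ranked} if it has ordinal Morley rank or, equivalently, if it realizes only countably many types over each countable set. A type is ranked if it contains a ranked set. Ranked sets are closed under finite unions, products, and definable images. The domain of a definable map is ranked if its image and all of its fibers are. If $\tp(a/E)$ is ranked and $e \in \dcl(Ea) \setminus \acl(E)$, then $\MR(a/Ee) < \MR(a/E)$.

\section{Isolated types have finite multiplicity}\label{isolated section}

In this section, we show that an isolated type has only finitely many strong types. We then use this to put the hypothesis on uncountable models into the finitary form needed later. The study of orbits on strong types in small theories is due to Newelski \cite{New}.

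Write $\stp(a/B) = \tp(a/\acl(B))$. For $F \supseteq B$, the group $\Aut(\M/F)$ acts on the space of types over $\acl(B)$, and we call its orbits $F$\emph{-orbits}. The $F$-orbit of $\stp(a/B)$ is $\{\stp(a'/B) : a' \equiv_F a\}$. So $F$-orbits are closed, and there are countably many of them. If $F \subseteq F' \subseteq \acl(F)$, then each $F$-orbit is a finite union of $F'$-orbits, which are therefore open in it. The \emph{multiplicity} of $\tp(a/B)$ is the size of the $B$-orbit of $\stp(a/B)$. Note that if $\tp(a/F)$ has finite multiplicity, then the $F$-orbit of $\stp(a/B)$ is finite.

\begin{lem}\label{orbits}
Suppose $B \subseteq B' \subseteq F$ and $K$ is an infinite $B'$-orbit of types over $\acl(B)$. Then some $F$-orbit is open in $K$, and the points with finite $F$-orbit are nowhere dense in $K$.
\end{lem}

\begin{proof}
As $K$ is compact, infinite, and homogeneous, it has no isolated points. By the Baire category theorem, every non-empty open $O \subseteq K$ contains a non-empty open set that lies within a single $F$-orbit. That orbit is open, hence infinite.
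\end{proof}

\begin{prop}\label{isolated fm}
Every isolated type over a finite set has finite multiplicity.
\end{prop}

\begin{proof}
Suppose $a \in M = M_B$ and $\tp(a/B)$ has infinite multiplicity. Apply Lemma \ref{deissler} to the property that the $F$-orbit of $\stp(a/B)$ is finite. We obtain $B'$ and $b$ such that the $B'$-orbit $K$ of $\stp(a/B)$ is infinite, but $\stp(a'/B)$ has finite $B'b$-orbit for every $a' \in M$ with $a' \equiv_{B'} a$. Since $\tp(a/B')$ is isolated and $\acl(B) \subseteq M$, these strong types are dense in $K$. This contradicts Lemma \ref{orbits}.
\end{proof}

\begin{cor}\label{over acl}
\text{ }
\begin{enumerate}
\item If $\tp(a/B)$ is isolated and $B \subseteq E \subseteq \acl(B)$, then $\tp(a/E)$ is isolated. In particular, $M_B$ is atomic, hence homogeneous, over $\acl(B)$.
\item If $\theta$ is $B$-definable and $\theta(M_B) \subseteq \acl(B)$, then every $M_B$-definable subset of $\theta$ is definable over $\acl(B)$.
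\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is immediate. For (2), let the subset be $\chi(\M,m)$ and let $\psi$ isolate $\stp(m/B)$. For every $m' \in \psi(M_B)$, the sets $\chi(\M,m')$ and $\chi(\M,m)$ agree on $\theta(M_B)$. By elementarity, they agree on $\theta$ for every $m' \in \psi(\M)$.
\end{proof}

\begin{prop}\label{generation}
Suppose $u$ is a non-realized global type finitely satisfiable in $\acl(B)$.
\begin{enumerate}
\item Every type over $B$ has a realization whose type over $\acl(B)\bar a$ is isolated, for some finite Morley sequence $\bar a$ in $u$ over $\acl(B)$.
\item Suppose $X \in u$ is $B$-definable. Then, for every $x$, there are a formula $\psi(y,\bar z)$ over $\acl(B)$ and a tuple $\bar a$ from $X$ such that $\psi(y,\bar a)$ isolates $\tp(x/\acl(B)\bar a)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (2) follows from (1) by applying an automorphism over $B$. For (1), write $A = \acl(B)$. Let $\G$ consist of those $F$ such that $\tp(F/A\bar a)$ is isolated for some finite Morley sequence $\bar a$ in $u$ over $A$. This class is closed under subsets and invariant under $\Aut(\M/A)$. We check the hypotheses of Lemma \ref{good}(2).

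Suppose $\bar a$ witnesses $F \in \G$ and $\tp(e/BF)$ is isolated. By Corollary \ref{over acl}(1), some formula $\chi$ isolates $\tp(e/AF)$. Choose $e' \models \chi$ whose type over $BF\bar a$ and the parameters of $\chi$ is isolated. By the same corollary, $\tp(e'/AF\bar a)$ is isolated, so $Fe' \in \G$. As $e' \equiv_{AF} e$, we have $Fe \in \G$.

Now let $N \supseteq B$ be a countable good model and let $z \models u|_N$, so $z \notin N$. Let $F \subseteq N$, let $\bar a$ witness $F \in \G$, and let $\chi(w,\bar a)$ isolate $\tp(F/A\bar a)$. Take $z' \models u|_{AF\bar a}$. We claim that $\chi(w,\bar a)$ isolates $\tp(F/A\bar az')$. If not, then for some $\rho$ over $A$,
\[
\models \rho(F,\bar a,z') \wedge \exists w\,\big(\chi(w,\bar a) \wedge \neg\rho(w,\bar a,z')\big).
\]
By finite satisfiability, the same holds with an element of $A$ in place of $z'$, which contradicts the choice of $\chi$. So the Morley sequence $\bar az'$ witnesses $Fz' \in \G$. As $z \equiv_{AF} z'$, the set $Nz$ is good.
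\end{proof}

\section{All types have finite multiplicity}\label{multiplicity section}

In this section, we remove the assumption of isolation from Proposition \ref{isolated fm}. The main case is the non-algebraic type of an almost minimal set. If this type had infinite multiplicity, then every definable set would look parameter-free near most of its strong types. We show that this first forces elimination of $\exists^{\infty}$, and then conflicts with Proposition \ref{generation}.

Until the end of the proof of Proposition \ref{almost minimal fm}, fix an almost minimal set $\theta$ and name its base. Let $A = \acl(\emptyset)$ and $M = M_\emptyset$. Let $p$ be the non-algebraic type over $\emptyset$ in $\theta$, and let $K$ be the space of its extensions to $A$. For $A$-definable $U \subseteq \theta$, let $[U] = \{\kappa \in K : U \in \kappa\}$, and call $U$ a \emph{neighborhood} of each $\kappa \in [U]$. Every element of $\theta$ either lies in $A$ or realizes $p$. So if $[U] = \emptyset$, then $U$ is a finite subset of $A$. Moreover, since $\theta(M) \subseteq A$,
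\begin{equation}\tag{$\dagger$}
\text{no non-empty $A$-definable set is contained in } p(\M).
\end{equation}

\begin{lem}\label{local}
Suppose $K$ is infinite, $Y \subseteq \theta^n$ is $F$-definable, and $\kappa \in K$ has an open $F$-orbit. Then $Y \cap U^n$ is $A$-definable for some neighborhood $U$ of $\kappa$.
\end{lem}

\begin{proof}
Suppose not. Then the conclusion fails at every point of the $F$-orbit $O$ of $\kappa$. Choose $\sigma \in \Aut(\M/A)$ such that $F' = \sigma(F)$ satisfies $\acl(F) \cap \acl(F') = A$, and let $Y' = \sigma(Y)$.

Let $U$ be a neighborhood of a point of $O$. The code of $Y \cap U^n$ lies in $\acl(F) \setminus A$, while the code of $Y' \cap U^n$ lies in $\acl(F')$. So $(Y \triangle Y') \cap U^n$ is non-empty. Choose a tuple in this set whose type over $FF'$ and the code of $U$ is isolated. Since $Y$ and $Y'$ agree on $A^n$, some coordinate of the tuple realizes $p$. The strong type of this coordinate lies in $[U]$ and, by Proposition \ref{isolated fm}, has finite $FF'$-orbit. Hence the points with finite $FF'$-orbit are dense in the open set $O$, contradicting Lemma \ref{orbits}.
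\end{proof}

\begin{lem}\label{elimination}
If $K$ is infinite, then $T^{\mathrm{eq}}$ eliminates $\exists^{\infty}$.
\end{lem}

\begin{proof}
Suppose $(Z_w)$ is a $\emptyset$-definable family with finite members $Z_{b_n}$ whose sizes tend to infinity. Let $b$ realize a limit of the types $\tp(b_n/A)$. Then $Z_b$ is infinite, but every formula in $\tp(b/A)$ is satisfied by some $b_n$.

By Lemma \ref{almost minimal}, there are $B \ni b$ and a non-realized global type that contains $Z_b$ and is finitely satisfiable in $\acl(B)$. By Lemma \ref{orbits}, choose $x \models p$ such that $\kappa = \stp(x/\emptyset)$ has an open $B$-orbit. By Proposition \ref{generation}(2), there are $f \in \acl(B)$, $\bar a \in Z_b^n$, and a formula $\psi$ with
\[
x \in \psi(\M,\bar a,f) \subseteq p(\M).
\]
Define an equivalence relation $E_{b,f}$ on $\theta$ by
\[
E_{b,f}(y,y') \iff \forall \bar z \in Z_b^n\,\big(\psi(y,\bar z,f) \leftrightarrow \psi(y',\bar z,f)\big).
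\]
The $Bf$-orbit of $\kappa$ is open. So, by Lemma \ref{local}, there is a neighborhood $U$ of $\kappa$ on which $E_{b,f}$ coincides with an $A$-definable equivalence relation $E$.

The formula $\exists v\,(E_{w,v} \cap U^2 = E)$ is over $A$ and holds of $w = b$. So it holds of some $b_n$. As $Z_{b_n}$ is finite, $E$ has finitely many classes, and each of them is $A$-definable. But the $E$-class of $x$ is contained in $\psi(\M,\bar a,f) \subseteq p(\M)$, contradicting $(\dagger)$.
\end{proof}

\begin{prop}\label{almost minimal fm}
The non-algebraic type of an almost minimal set has finite multiplicity.
\end{prop}

\begin{proof}
Suppose $K$ is infinite. Let $G$ be the profinite group of elementary permutations of $A$. For $\kappa \in K$, the orbits of its stabilizer $G_\kappa$ are exactly the $x$-orbits, for any $x \models \kappa$.

Fix $\kappa \in K$ and $x_0 \models \kappa$. By $(\dagger)$, we may extend $\kappa$ to a global type $u$ finitely satisfiable in $A$. By Lemma \ref{orbits}, there is a type over $x_0$ extending $p$ whose realizations have strong types with open $x_0$-orbit. Apply Proposition \ref{generation}(1) to this type, with $B = \{x_0\}$. We obtain $\kappa' \in K$ with open $G_\kappa$-orbit and a non-empty subset of $\kappa'(\M)$ definable over $\acl(x_0)\bar a$, where $\bar a$ consists of realizations of $\kappa$. The union of its finitely many conjugates over $Ax_0\bar a$ is definable over $Ax_0\bar a$ and is still contained in $\kappa'(\M)$.

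So we may choose $n$ least such that there is a non-empty set
\[
Y = \psi(\M,a_1,\ldots,a_n) \subseteq \kappa'(\M),
\]
with $\psi$ over $A$ and every $a_i \models \kappa$. By $(\dagger)$, $n \geq 1$.

\medskip
\textbf{Claim 1}: There are neighborhoods $U$ of $\kappa$ and $U'$ of $\kappa'$ such that, for every $\kappa_1 \in [U]$, each point of $[U']$ has an open $G_{\kappa_1}$-orbit.

\emph{Proof of claim}: Choose $U'$ with $[U'] \subseteq G_\kappa\kappa'$. The subgroup $H \leq G$ fixing the code of $U'$ is open, so $H\kappa$ is open in $K$. Choose $U$ with $[U] \subseteq H\kappa$. If $\kappa_1 = h\kappa$ with $h \in H$, then $[U'] = h[U']$ is contained in the single $G_{\kappa_1}$-orbit of $h\kappa'$. \qed

\medskip
For $\bar z \in \theta^{n-1}$, let $Z_{\bar z}$ be the set of codes of the sets $\psi(\M,x,\bar z) \cap U'$, as $x$ ranges over $U$.

\medskip
\textbf{Claim 2}: If $\bar c \in \theta(M)^{n-1}$, then $Z_{\bar c}$ is finite.

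\emph{Proof of claim}: A definable subset of $A$ is finite, so it suffices to show that $Y_x = \psi(\M,x,\bar c) \cap U'$ is $A$-definable for every $x \in U$. As $\bar c$ lies in $A$, this is clear if $x \in A$. Otherwise $\stp(x/\emptyset) \in [U]$. By Claim 1 and Lemma \ref{local}, each point of $[U']$ has a neighborhood on which $Y_x$ is $A$-definable. Finitely many of these neighborhoods cover $[U']$, and they cover all of $U'$ except for a finite subset of $A$. \qed

\medskip
By Lemma \ref{elimination} and elementarity, $Z_{\bar z}$ is finite for all $\bar z \in \theta^{n-1}$. Hence the code of $Y = Y \cap U'$ is algebraic over $Aa_2\ldots a_n$. The union of the conjugates of $Y$ over $Aa_2\ldots a_n$ is then a non-empty subset of $\kappa'(\M)$ definable over that set. This contradicts the choice of $n$.
\end{proof}

\begin{thm}\label{fm}
Every type over a finite set has finite multiplicity.
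\end{thm}

\begin{proof}
We may name the base. Let $\G$ be the class of those $F$ for which $\tp(F/\emptyset)$ has finite multiplicity. It is closed under subsets. If $F \in \G$ and $\tp(a/F)$ has finite multiplicity, then $Fa \in \G$. By Proposition \ref{isolated fm}, this applies whenever $\tp(a/F)$ is isolated.

Let $N$ be a countable good model. By Lemma \ref{almost minimal}, there are finite sets $B_0 \subseteq B_1 \subseteq \cdots$ with union $N$ and sets $\theta_0 \supseteq \theta_1 \supseteq \cdots$ with $\theta_n$ almost minimal over $B_n$. By compactness, choose $z \in \bigcap_n \theta_n$ outside $N$. By Proposition \ref{almost minimal fm}, each $\tp(z/B_n)$ has finite multiplicity, so $Nz$ is good. We conclude by Lemma \ref{good}(2).
\end{proof}

\section{There is a strongly minimal set}\label{sm section}

Theorem \ref{fm} allows us to name infinitely many algebraic elements while remaining within the class of Kueker theories. This removes the hypothesis on $\dcl(\emptyset)$ from Tanovi\'c's theorem.

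\begin{cor}\label{nsop}
$T$ does not have the strict order property.
\end{cor}

\begin{proof}
By Lemma \ref{almost minimal}, applied to the home sort, there are a finite set $B$ and a countably infinite set $C \subseteq \acl(B)$, both of which we may take in the home sort. Let $T'$ be the expansion of $T$ by constants for $BC$.

Suppose $N \models T'$ is uncountable, $F \subseteq N$, and $s$ is a type over $BCF$. Extend $s$ to a type $s'$ over $\acl(BF)$. By Theorem \ref{fm}, $s'$ is implied by its restriction to a finite subset of $\acl(BF) \subseteq N$. So it is realized in $N$. Hence $T'$ is a Kueker theory, and Fact \ref{known}(2) applies to it.
\end{proof}

The next proposition is closely related to the density of strongly minimal types, which is proved in \cite{Tan} when $\dcl(\emptyset)$ is infinite. We give a direct argument for the statement that we need.

\begin{prop}\label{sm}
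There are $B$ and a $B$-definable strongly minimal set $D$ such that $D \cap \acl(B)$ is infinite.
\end{prop}

\begin{proof}
Let $D$ be almost minimal, and name its base. By Proposition \ref{almost minimal fm}, after naming finitely many algebraic elements and shrinking $D$, we may assume that its non-algebraic type $p$ has a unique extension to $\acl(\emptyset)$. Let $M = M_\emptyset$. By Corollary \ref{over acl}(2), every $M$-definable subset of $D$ is finite or cofinite.

Suppose $D$ is not strongly minimal. Then there is a $\emptyset$-definable family $(Z_w)$ of subsets of $D$ with finite members $Z_{b_n}$, $b_n \in M$, whose sizes tend to infinity. Let $b$ realize a limit of the types $\tp(b_n/M)$, so that $Z_b$ is infinite. By Lemma \ref{almost minimal}, there are $B \ni b$ and a non-realized global type that contains $Z_b$ and is finitely satisfiable in $\acl(B)$.

Let $\bar f$ enumerate $\acl(B)$, and let $J$ be the set of tuples $(b',\bar f')$ from $M$, in the same sorts as $(b,\bar f)$, such that $Z_{b'}$ is finite. Then $\tp(b\bar f/M)$ is finitely satisfiable in $J$. So we may choose $x \in D \setminus M$ such that $\tp(b\bar f/Mx)$ is also finitely satisfiable in $J$. By Proposition \ref{generation}(2), there are $f \in \acl(B)$, $\bar a \in Z_b^n$, and a formula $\psi$ with
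\[
x \in \psi(\M,\bar a,f) \subseteq p(\M).
\]

Let $C_0 \subseteq D(M)$ be finite. As $C_0 \subseteq \acl(\emptyset)$, the pair $(b,f)$ satisfies
\[
\exists \bar z \in Z_b^n\,\big(x \in \psi(\M,\bar z,f) \subseteq D \setminus C_0\big).
\]
So this also holds for some $b',f' \in M$ with $Z_{b'}$ finite, and the witness $\bar z$ then lies in $M$. The set $\psi(\M,\bar z,f')$ is $M$-definable and contains $x$, so it is cofinite in $D$.

Thus, for every finite $C_0 \subseteq D(M)$, some instance of $\psi$ over $M$ is a cofinite subset of $D$ avoiding $C_0$. The complement of such an instance in $D$ is a finite subset of $M$, so we obtain a strictly decreasing sequence of instances of $\psi$. This contradicts Corollary \ref{nsop}.
\end{proof}

\section{Prime models contain no ladders}\label{ladder section}

From now on, we fix $D$ as in Proposition \ref{sm} and name its base. The generic type of $D$ is finitely satisfiable in $\acl(\emptyset)$, so Proposition \ref{generation} applies to it over any $B$. In this section, we fix $B$ and let $M = M_B$. Since the non-algebraic type in $D$ over $B$ is not isolated, we have $D(M) \subseteq \acl(B)$. By elementarity, it follows that $M \cap \dcl(D) \subseteq \acl(B)$.

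We first show that every extension of $M$ is detected by $D$. This yields an inductive description of the $M$-definable sets, along which we will prove that there are no ladders.

\begin{lem}\label{maximal}
If $x \notin M$, then some element of $\dcl(Mx) \cap \dcl(D)$ lies outside $M$.
\end{lem}

\begin{proof}
Suppose not, and let $y$ be a finite tuple from $Mx$. By Proposition \ref{generation}(2), there are $\psi$ over $\acl(B)$ and $\bar d \in D^n$ such that $\psi(y,\bar d)$ holds and $\psi(v,\bar d) \vdash \tp(y/B)$. Let $W = \{\bar z \in D^n : \psi(y,\bar z)\}$. By Fact \ref{sm facts}(1), the code of $W$ lies in $\dcl(Mx) \cap \dcl(D)$, hence in $\acl(B)$. So
\[
\forall \bar z \in D^n\,\big(\psi(v,\bar z) \leftrightarrow \bar z \in W\big)
\]
is a consistent formula over $\acl(B)$ that implies $\tp(y/B)$. Taking the disjunction of its conjugates, we see that $\tp(y/B)$ is isolated.

Thus $Mx$ is atomic over $B$. By Lemma \ref{good}(1), it is contained in a countable model atomic over $B$, contradicting Lemma \ref{small}.
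\end{proof}

\begin{defn}
We define classes $\C_\gamma$ of $M$-definable sets by induction on the ordinal $\gamma$. The class $\C_0$ consists of the finite sets. For $\gamma>0$, a set $Y$ is in $\C_\gamma$ if, for some $n \geq 0$, there is an $M$-definable family $(Y_d)_{d \in D^n}$ with union $Y$ such that
\[
Y_c \in \C_{<\gamma} := \bigcup_{\beta<\gamma} \C_\beta \qquad \text{for every } c \in D(M)^n.
\]
\end{defn}

No condition is placed on $Y_d$ when $d$ is outside $M$. The classes increase with $\gamma$. By a straightforward induction, each is closed under $M$-definable subsets, $M$-definable images, finite unions, and finite products.

\begin{lem}\label{exhaust}
Every $M$-definable set belongs to some $\C_\gamma$.
\end{lem}

\begin{proof}
Fix a sort, and let $\Pi$ be the closed set of types over $M$ in that sort which contain no member of any $\C_\gamma$. By compactness, it suffices to show that $\Pi$ is empty.

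No type in $\Pi$ is realized in $M$. For $M$-definable partial functions $f$ and $g$, with $g$ defined on a subset of some $D^n$, let $\Pi_{f,g}$ consist of those types in $\Pi$ whose realizations $x$ satisfy $f(x) \in g(D^n) \setminus M$. These countably many closed sets cover $\Pi$, by Lemma \ref{maximal}. If $\Pi \neq \emptyset$, the Baire category theorem gives $f$, $g$, and an $M$-definable set $Y$ such that $Y$ belongs to some type in $\Pi$, and all such types lie in $\Pi_{f,g}$. We may assume that $f$ is defined on $Y$ and $f(Y) \subseteq g(D^n)$.

Let $Y_d = \{x \in Y : f(x) = g(d)\}$, which is empty if $g(d)$ is undefined. For $c \in D(M)^n$, no type in $\Pi$ contains $Y_c$. So, by compactness, $Y_c$ lies in some $\C_\beta$. Hence $Y$ lies in some $\C_\gamma$, a contradiction.
\end{proof}

Suppose $(Y_d)_{d \in D^n}$ is an $M$-definable family and $\varphi(x,y)$ is a formula over $M$. We write $t_d(b)$ for the code of the \emph{trace} $\varphi(\M,b) \cap Y_d$. For a tuple $\bar c = (c_1,\ldots,c_k)$ of elements of $D^n$, we write $t_{\bar c}(b) = (t_{c_1}(b),\ldots,t_{c_k}(b))$. The next lemma says that the trace on a generic member of the family is determined by finitely many other traces.

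\begin{lem}\label{generic trace}
Suppose $N \succ M$, $w$ is a finite tuple from $D(N)$, and $q$ is a global type in $D^n$ definable over $Mw$. Then there is a finite tuple $\bar c$ of elements of $D(N)^n$ such that, for every $b$, there is an $M$-definable partial function $h$ with
\[
\{d \in D^n : t_d(b) = h(w,\bar c,t_{\bar c}(b),d)\} \in q.
\]
\end{lem}

\begin{proof}
By Fact \ref{sm facts}(1) and (2), Lemma \ref{onesided} applies to $q$ and the formula $t_d(y) = t_d(y')$, with $d$ as the first variable and $(y,y')$ as the second. It gives $\bar c$ such that, if $t_{\bar c}(b) = t_{\bar c}(b')$, then $d \mapsto t_d(b)$ and $d \mapsto t_d(b')$ have the same germ at $q$. So the germ of $d \mapsto t_d(b)$ is definable over $Mw\bar c\,t_{\bar c}(b)$. We conclude by Fact \ref{sm facts}(3), with $E = Mw\bar c$.
\end{proof}

For an $M$-definable set $Y$ and a formula $\varphi(x,y)$ over $M$, let $\Tr_\varphi(Y)$ be the $M$-definable set of codes of the sets $\varphi(\M,b) \cap Y$, as $b$ ranges over $\M$.

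\begin{prop}\label{traces}
If $Y \in \C_\gamma$, then $\Tr_\varphi(Y) \in \C_\gamma$.
\end{prop}

\begin{proof}
We argue by induction on $\gamma$, the case $\gamma = 0$ being clear. Let $(Y_d)_{d \in D^n}$ witness $Y \in \C_\gamma$, and fix $b$. By Fact \ref{sm facts}(2) and Lemma \ref{generic trace}, every global type in $D^n$ contains a set of the form
\[
\{d \in D^n : t_d(b) = h(w,\bar c,t_{\bar c}(b),d)\},
\]
with $h$ definable over $M$ and with $w,\bar c$ from $D$. Finitely many of these sets cover $D^n$. By Fact \ref{sm facts}(1), each of them is definable over a finite tuple from $D$. So the function $d \mapsto t_d(b)$ is definable over $M$, a finite tuple from $D$, and finitely many of its own values. The same is then true of the set $\varphi(\M,b) \cap Y$. In other words, the code of this set has the form
\[
g(w,\bar c,t_{\bar c}(b)),
\]
where $g$ is an $M$-definable partial function, $w$ is a tuple from $D$, and $\bar c$ is a tuple of elements of $D^n$.

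By compactness, finitely many functions $g$ suffice for all $b$. Hence $\Tr_\varphi(Y)$ is contained in a finite union of sets of the form $\bigcup_{w,\bar c} V_{w,\bar c}$, where
\[
V_{w,\bar c} = \{g(w,\bar c,t_{\bar c}(b)) : b \in \M\}.
\]
If $w$ and $\bar c$ are in $M$, then $V_{w,\bar c}$ is an $M$-definable image of a subset of $\prod_i \Tr_\varphi(Y_{c_i})$. So it is in $\C_{<\gamma}$, by induction. Therefore $\Tr_\varphi(Y) \in \C_\gamma$.
\end{proof}

\begin{thm}\label{no ladder}
$M$ contains no ladder.
\end{thm}

\begin{proof}
By Lemma \ref{exhaust}, it suffices to show, by induction on $\gamma$, that there is no ladder $(a_i),(b_i)$ in $M$, for any formula $\varphi$ over $M$, with all $a_i$ in a set $Y \in \C_\gamma$. This is clear if $Y$ is finite.

Suppose $\gamma>0$ and we are given such a ladder. Let $(Y_d)_{d \in D^n}$ witness $Y \in \C_\gamma$, and choose $d_i \in D(M)^n$ with $a_i \in Y_{d_i}$. Passing to a subsequence, we may assume that $\tp(d_i/M)$ converges. Let $q$ be the global $M$-definable extension of the limit.

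Apply Lemma \ref{generic trace} with $N = M$ and $w$ empty, obtaining $\bar c$ in $M$. Since $q$ is definable over $M$, compactness shows that finitely many functions $h$ suffice for all $b$. Passing to a subsequence, we may assume that a single $h$ works for every $b_j$. That is, letting
\[
W(y) = D^n \setminus \{d : t_d(y) = h(\bar c,t_{\bar c}(y),d)\},
\]
we have $W(b_j) \notin q$ for all $j$.

For each $j$, it follows that $d_i \notin W(b_j)$ for all large $i$. So we may assume that $d_i \notin W(b_j)$ whenever $i>j$. By Ramsey's theorem, we may also assume that $d_i \in W(b_j)$ holds either for all $i<j$ or for no $i<j$. The first alternative gives a ladder with one side in $D^n$, which is impossible by Fact \ref{sm facts}(1). Therefore, for all $i \neq j$,
\[
\models \varphi(a_i,b_j) \iff a_i \text{ belongs to the set coded by } h(\bar c,t_{\bar c}(b_j),d_i).
\]
Thus the sequences $(a_id_i)_{i<\omega}$ and $(t_{\bar c}(b_j))_{j<\omega}$ form a ladder in $M$. The second sequence lies in $\prod_l \Tr_\varphi(Y_{c_l})$, which is in $\C_{<\gamma}$ by Proposition \ref{traces}. Interchanging the two sequences contradicts the induction hypothesis.
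\end{proof}

\section{Kueker theories are $\omega$-stable}\label{stable section}

Theorem \ref{no ladder} does not by itself give stability, since an infinite ladder need not lie in the prime model over a finite set. However, it gives enough local stability to show that every infinite isolated type has an infinite ranked quotient. We then use Lemma \ref{deissler} once more to show that the process of taking such quotients terminates.

\begin{lem}\label{invariant}
Suppose $X$ isolates a complete type over $\acl(B)$. Then $X$ belongs to a type over $M_B$ that is definable over $\acl(B)$. If $X$ is infinite, this type is not realized in $M_B$.
\end{lem}

\begin{proof}
Let $M = M_B$ and $H = \Aut(M/\acl(B))$. By Corollary \ref{over acl}(1), an element of $M$ with finite $H$-orbit lies in $\acl(B)$.

Let $P$ be a non-empty closed $H$-invariant set of types over $M$ containing $X$, and let $\varphi(x,y)$ be a formula over $\emptyset$. By Theorem \ref{no ladder} and Lemma \ref{stable model}(1), the $\varphi$-types of the members of $P$ are definable, so they form a countable compact space. This space has finitely many points of maximal Cantor--Bendixson rank, and $H$ permutes them. The definition of any one of them therefore has its code in $\acl(B)$. The members of $P$ with that $\varphi$-type again form a non-empty closed $H$-invariant set.

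Treating each formula in turn and intersecting, we obtain the desired type. If it is realized by $a \in M$, then $a \in \acl(B)$, so $X = \{a\}$.
\end{proof}

\begin{lem}\label{quotient}
If $\tp(a/B)$ is isolated and non-algebraic, then there is $e \in \dcl(Ba) \setminus \acl(B)$ such that $\tp(e/B)$ is ranked.
\end{lem}

\begin{proof}
It suffices to find such an $e$ in $\acl(Ba)$, as we may replace it by the code of its finite set of conjugates over $Ba$. Let $M = M_B$ contain $a$, let $X$ isolate $\stp(a/B)$, and let $p$ be the type over $M$ given by Lemma \ref{invariant} for $X$.

Let $x \models p$. By Lemma \ref{maximal}, there are $m \in M$ and a $\emptyset$-definable partial function $f$ such that $f(x,m) \notin M$ and $f(x,m) \in S$, where $S$ is a $\emptyset$-definable image of a subset of some $D^n$. In particular, $S$ is ranked. Using a default value in $S(M) \subseteq \acl(B)$, we may make $f$ into a total $\acl(B)$-definable function with values in $S$. Let $\Psi$ isolate $\stp(m/B)$, and let $q$ be the type given by Lemma \ref{invariant} for $\Psi$.

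Since $q$ is definable over $\acl(B)$, there is an $\acl(B)$-definable equivalence relation $E$ on $X$ such that, for $x_1,x_2 \in X(M)$,
\[
E(x_1,x_2) \iff \big(f(x_1,y) = f(x_2,y)\big) \in q.
\]

\textbf{Claim 1}: $X/E$ is ranked.

\emph{Proof of claim}: By Theorem \ref{no ladder} and Lemma \ref{onesided}, there are $m_1,\ldots,m_k \in \Psi(M)$ such that $\bigwedge_i f(x_1,m_i) = f(x_2,m_i)$ implies $E(x_1,x_2)$. This holds for $x_1,x_2 \in X(M)$, and hence on all of $X$. So $X/E$ is a definable image of a subset of $S^k$. \qed

\medskip
\textbf{Claim 2}: $E$ has more than one class.

\emph{Proof of claim}: Suppose not, and let $\varphi(v,y)$ be the formula $f(v,y) = f(a,y)$. Then $d_q\varphi(v)$ holds on $X(M)$, so it belongs to $p$. By Lemma \ref{stable model}(2), $d_p\varphi(y) \in q$, so this formula is satisfied by some $m' \in \Psi(M)$. That is, $p$ contains the formula $f(v,m') = s$, where $s = f(a,m') \in M$. Choose $\tau \in \Aut(M/\acl(B))$ with $\tau(m') = m$. As $\tau$ fixes $p$, we get $f(x,m) = \tau(s) \in M$, a contradiction. \qed

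\medskip
Since $X$ is complete over $\acl(B)$, Claim 2 shows that $e = a/E$ is not in $\acl(B)$. By Claim 1, $e$ is as required.
\end{proof}

\begin{prop}\label{ranked}
Every isolated type over a finite set is ranked.
\end{prop}

\begin{proof}
Suppose $a \in M = M_B$ and $\tp(a/B)$ is not ranked. Apply Lemma \ref{deissler} to the property that $\tp(a/F)$ is ranked, and replace $B$ by the resulting $B'$. Then $\tp(a/B)$ is isolated by a set $X$ which is not ranked, and there is $b \in M$ such that $\tp(a'/Bb)$ is ranked for every $a' \in X(M)$.

We choose $e_1,e_2,\ldots \in \dcl(Ba)$ so that $\tp(e_{n+1}/Be_{\leq n})$ is ranked and non-algebraic for all $n$. Suppose $e_{\leq n}$ has been chosen. All the types involved are isolated, so $\tp(e_{\leq n}/B)$ is ranked. As $X$ is not ranked, $a \notin \acl(Be_{\leq n})$. So Lemma \ref{quotient}, applied over $Be_{\leq n}$, provides $e_{n+1}$.

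Write $e_n = f_n(a)$, where $f_n$ is a $B$-definable function on $X$. The types over $Bb$ of the sequences $(f_n(a'))_{n \geq 1}$, for $a' \in X$, form a countable compact space. Let $\chi(f_{\leq k}(x),b)$ isolate a point of this space, and choose $a' \in X(M)$ satisfying this formula.

Let $n \geq k$. Since $a' \equiv_B a$, we have $f_{n+1}(a') \notin \acl(Bf_{\leq n}(a'))$. So there is a conjugate $a''$ of $a'$ over $Bf_{\leq n}(a')$ with $f_{n+1}(a'') \notin \acl(Bbf_{\leq n}(a'))$. As $a''$ also satisfies $\chi(f_{\leq k}(x),b)$, the two sequences have the same type over $Bb$. Therefore
\[
f_{n+1}(a') \notin \acl(Bbf_{\leq n}(a')) \qquad \text{for all } n \geq k.
\]
Since $\tp(a'/Bb)$ is ranked, the ordinals $\MR(a'/Bbf_{\leq n}(a'))$, for $n \geq k$, form an infinite strictly decreasing sequence, a contradiction.
\end{proof}

\begin{thm}\label{main}
Every Kueker theory is $\omega$-stable and $\aleph_1$-categorical.
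\end{thm}

\begin{proof}
We continue to work with the base of $D$ named. By Proposition \ref{generation}(2), every element $x$ lies in a set isolating a complete type over $\acl(\emptyset)\bar d$, for some finite tuple $\bar d$ from $D$. By Proposition \ref{ranked}, this set is ranked.

Let $E \supseteq \acl(\emptyset)$ be countable. There are only countably many possibilities for $\tp(\bar d/E)$. For fixed $\bar d$, there are countably many ranked sets definable over $\acl(\emptyset)\bar d$, and each realizes countably many types over $E\bar d$. So there are only countably many possibilities for $\tp(x/E)$.

Thus the theory is $\omega$-stable, and so is the original theory without the added constants. By Fact \ref{known}(1), the latter is $\aleph_1$-categorical.
\end{proof}

This proves the main theorem. We record what it says about the unstable classes discussed in the introduction.

\begin{cor}
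Suppose $T$ is a countable complete theory which is not $\aleph_0$-categorical and not $\omega$-stable; for example, $T$ may be any unstable simple or NSOP$_1$ theory that is not $\aleph_0$-categorical. Then $T$ has a model of cardinality $\aleph_1$ omitting a type over a finite set.
\end{cor}

\begin{proof}
By Theorem \ref{main}, some uncountable model omits a type over a finite set. Take an elementary submodel of cardinality $\aleph_1$ containing that set.
\end{proof}

\end{document}
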